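# Typical and averaged localization length of the hyperbolic supersymmetric σ-model in three dimensions

Claude

*Autonomous unpublished manuscript*

We study the non-linear $\sigma$-model with target space $H^{2|2}$, the hyperbolic superplane, at its localization transition. We prove that on $\mathbb Z^d$ the typical and the averaged localization length agree up to logarithmic factors. Both diverge at the transition, and their common exponent satisfies $\nu\ge 2/d$. At the critical point the typical intensity decays no faster than $\exp(-C\ln^2|x|)$, and the conductance stays above a fixed constant with positive probability at every scale. This excludes, in three dimensions, the exponentially localized critical states of the Bethe lattice.

## I. INTRODUCTION

Scaling theory describes the Anderson transition by a single diverging length. Supersymmetric $\sigma$-models on the Bethe lattice behave differently: their states are still localized at the critical point, and the inverse participation ratio jumps [1]. Mirlin and Fyodorov attributed this to the infinite dimension of the tree [2]. Dupré [3] tested the question by simulating the $H^{2|2}$ model on cubic lattices of side at most 10. His data indicate a continuous transition with one-parameter scaling, at $\gamma_c=0.038\pm0.004$ and with $\nu=1.15\pm0.15$.

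Much has since been proved about this model. It is exponentially localized at small $\gamma$ [4,5] and delocalized at large $\gamma$ for $d\ge3$ [6]. It describes the vertex-reinforced jump process [7] and is equivalent to a random Schrödinger operator [8–10]. It is monotone in its couplings, so the jump process has a unique threshold of transience [11]. Its critical behavior on trees is known [12]. These works do not describe the decay of the states at or near the transition on $\mathbb Z^d$.

One difficulty is that there are two localization lengths. The averaged length $\xi_{\rm av}$ can be dominated by rare configurations, whereas $\xi_{\rm typ}$ describes a typical one. On random graphs only the first diverges [13]. In the random transverse-field Ising chain both diverge, but with different exponents, and the typical one violates the bound $\nu\ge2/d$ of Chayes, Chayes, Fisher and Spencer [14,15]. A single exponent is generally expected for the Anderson transition in finite dimensions [13], although this has been questioned [16].

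Our aim is to decide this question for the $H^{2|2}$ model. With suitable normalizations, we prove for $\gamma$ close to $\gamma_c$ that

$$
\frac{c\,\xi_{\rm av}}{\ln^2(2+\xi_{\rm av})}\le\xi_{\rm typ}\le\xi_{\rm av},
\qquad
\xi_{\rm typ}\ge \frac{c\,|\gamma-\gamma_c|^{-2/d}}{\ln^2|\gamma-\gamma_c|}.
$$

The main step is an exploration algorithm that converts a lower bound on a fractional moment into a lower bound on the typical value, on any graph of bounded degree.

Section II defines the model and the two lengths. Section III derives composition rules for effective couplings. Section IV contains the algorithm, the results and their limitations, and Section V concludes.

## II. THE MODEL

### A. Definition of the model

Let $\mathcal G$ be a finite connected graph with degrees at most $2d$, where $d\ge2$. Fix a site $x$. After the fermionic and angular variables are integrated out, the model is the probability measure

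$$
\mu_x(dt)=e^{-\gamma\sum_{y\sim z}[\cosh(t_y-t_z)-1]}
\Big(\sum_{\mathcal T}\prod_{yz\in\mathcal T}\gamma e^{t_y+t_z}\Big)^{1/2}
\prod_{y\ne x}\frac{e^{-t_y}dt_y}{\sqrt{2\pi}},\qquad t_x=0, \tag{1}
$$

where $\mathcal T$ runs over spanning trees. We write $\psi_y=e^{t_y}$. This is the ratio $\omega_y/\omega_x$ in Eqs. (29)–(33) of Ref. [3], and it plays the role of a relative wave-function intensity. Integrating over $\omega_x$ in those equations gives the inverse participation ratios

$$
P_q=\mathbb E\,\Sigma^{1-q},\qquad \Sigma=\sum_y\psi_y. \tag{2}
$$

All couplings will lie in a fixed compact interval $I\subset(0,\infty)$. Constants $c,C,K$ depend only on $d$ and $I$. We put $\Lambda_R=[-R,R]^d\cap\mathbb Z^d$, with free boundary conditions, and $|x|=\max_i|x_i|$ for lattice sites. We use the concave, subadditive function

$$
\Phi(u)=\min(u,1)^{1/4}.
$$

### B. Correlation functions and physical quantities

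The typical intensity is $e^{-T}$, where

$$
T_{\mathcal G}(x,y)=-\mathbb E_{\mu_x}\ln\psi_y,\qquad
T(x)=\lim_{n\to\infty}T_{\Lambda_n}(0,x),\qquad
\lambda=\lim_{n\to\infty}\frac{T(ne_1)}n. \tag{3}
$$

The existence of these limits is shown in Section III A.

The averaged decay rate is

$$
m=-\lim_{R\to\infty}\frac{\ln a(R)}R,\qquad a(R)=\mathbb E\,\Phi\big(g(\{0\},\Lambda_R^c)\big). \tag{4}
$$

Here $g(S,Y)$ is the effective coupling, or dimensionless conductance, between two sets of sites, defined in Section III C. We set $\xi_{\rm typ}=1/\lambda$ and $\xi_{\rm av}=1/(4m)$.

### C. A simple illustration

On a tree the measure (1) factorizes. The increments of $t$ along the bonds are independent, with density

$$
\sqrt{\gamma/2\pi}\;e^{-s/2-\gamma(\cosh s-1)} .
$$

Their mean is strictly negative for every $\gamma$. On the Bethe lattice, therefore, the typical intensity decays exponentially even at $\gamma_c$. We will show that this does not happen on $\mathbb Z^d$.

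## III. EFFECTIVE COUPLINGS

### A. The random operator

Let $B$ be a finite set, $W$ a symmetric matrix on $B$ with non-negative entries, and $\eta\ge0$ a vector. For a potential $V$ put $H=\operatorname{diag}V-W$ and $G=H^{-1}$, and define

$$
\nu^{W,\eta}(dV)=\mathbf 1_{H>0}\,
\frac{\exp\left(-\tfrac12\,\mathbf 1\cdot H\mathbf 1-\tfrac12\,\eta\cdot G\eta+\eta\cdot\mathbf 1\right)}{\sqrt{\det H}}
\prod_{z\in B}\frac{dV_z}{\sqrt{2\pi}}. \tag{5}
$$

We use four published facts.

1. The measure (5) has total mass one [8–10].
2. Let $B$ be the disjoint union of $O$ and $F$. Then $V_O$ has law $\nu^{W_{OO},\,\eta_O+W_{OF}\mathbf 1}$. Given $V_O$, the law of $V_F$ is $\nu^{\hat W,\hat\eta}$, where [9,10]
$$
\hat W=W_{FF}+W_{FO}H_{OO}^{-1}W_{OF},\qquad \hat\eta=\eta_F+W_{FO}H_{OO}^{-1}\eta_O .
$$
The corresponding Green function $\hat G$ is the block $G_{FF}$.
3. Take $B=\mathcal G$, $\eta=0$ and $W=\gamma A$, with $A$ the adjacency matrix. Then $G(x,\cdot)/G(x,x)$ has the law of $\psi$ under $\mu_x$ [8].
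4. For convex $\varphi$, the expectation $\mathbb E\varphi(\psi_y)$ does not increase when couplings are increased or bonds are added [11].

By fact 2, the potential on a subset $B$ of a graph has law (5), with $\eta_z$ equal to $\gamma$ times the number of neighbors of $z$ outside $B$. This also defines $V$ on $\mathbb Z^d$. If two disjoint sets are not joined by a bond, the density on their union factorizes, so their potentials are independent.

For a single site, the scalar $H$ is the reciprocal of an inverse Gaussian variable when $\eta>0$, and

$$
\mathbb EH=\eta+1. \tag{6}
$$

In particular $\mathbb EV_z\le2d\gamma+1$.

Because $H>0$, the Green function has a convergent expansion in walks. A walk contributes a factor $\gamma$ for each step and $1/V_z$ for each visit to $z$. Splitting walks at their first visit to $y$ gives

$$
G(x,z)\ge \frac{G(x,y)\,G(y,z)}{G(y,y)} .
$$

Hence $T_{\mathcal G}$ satisfies the triangle inequality.

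Attaching pendant sites does not change the law of $\psi$ on the old sites. By fact 4, $T_{\mathcal G}$ therefore decreases when $\mathcal G$ is enlarged. It is non-negative, since $\mathbb E\psi_y\le1$ by (7) below. So $T(x)$ exists and equals the infimum of $T_{\mathcal G}(0,x)$ over finite connected subgraphs of $\mathbb Z^d$. It is subadditive and invariant under lattice symmetries, and thus $\lambda$ exists.

### B. A priori bounds

The next bounds are of the type used in the fractional moment method [17], which was applied to this model in Ref. [5]. For a non-negative vector $u$, write $|u|=\sum_z u_z$.

**Lemma 1.** *Under any measure (5), and for all vectors $u,v\ge0$,*

$$
\mathbb E\,u\cdot G\eta\le|u|,\qquad \mathbb E\,(u\cdot Gv)^{1/4}\le4\,(|u||v|)^{1/4}. \tag{7}
$$

*If $\eta=u+v$, then also*

$$
\mathbb E\,\Phi(u\cdot Gv)\le\Phi(|v|)\,\min(1,4|u|^{1/4}). \tag{8}
$$

*Proof.* For $k>0$, the normalization of $\nu^{W,\eta+ku}$ reads

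$$
\mathbb E\exp\left(-k\,u\cdot G\eta-\tfrac12k^2\,u\cdot Gu\right)=e^{-k|u|}.
$$

The entries of $G$ are non-negative. Dropping the quadratic term gives $\mathbb E(1-e^{-k\,u\cdot G\eta})\le k|u|$. Dividing by $k$ and letting $k\to0$ proves the first bound.

Now let $|u|=1$, drop the linear term instead, and take $k^2=2/r$. This gives $\mathbb P(u\cdot Gu\ge r)\le3/\sqrt r$, whence $\mathbb E(u\cdot Gu)^{1/4}\le4$. The second bound follows from $(u\cdot Gv)^2\le(u\cdot Gu)(v\cdot Gv)$ and the Cauchy–Schwarz inequality.

If $\eta=u+v$, the first bound gives $\mathbb E\,u\cdot Gv\le\min(|u|,|v|)$. By Jensen's inequality, the left side of (8) is at most $\min(\Phi(|u|),\Phi(|v|))$. This proves (8) for $|v|>1$. For $|v|\le1$, combine it with the second bound in (7). ∎

### C. Composition rules

Let $S$ and $Y$ be disjoint non-empty sets whose union has finite complement. Define $g(S,Y)$ as the sum over walks from $S$ to $Y$ whose intermediate sites avoid $S\cup Y$. Each step has weight $\gamma$, and each intermediate visit has weight $1/V_z$. Put

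$$
f(S,Y)=\mathbb E\,\Phi(g(S,Y)).
$$

Split the remaining sites into two sets $F$ and $O$. Consider walks with all intermediate sites in $O$, and let

- $g_0$ be their sum from $S$ to $Y$;
- $M(z)$ be their sum from $S$ to $z\in F$;
- $N(z)$ be their sum from $z\in F$ to $Y$.

These quantities depend only on $V_O$. By fact 2, the conditional law of $V_F$ has $\hat\eta=M+N$. Splitting walks at their first and last visits to $F$ gives

$$
g(S,Y)=g_0+M\cdot\hat GN,\qquad g(S\cup F,Y)=g_0+|N|. \tag{9}
$$

**Lemma 2.**

(a) *$f$ is increasing in each argument, and $f(S_1\cup S_2,Y)\le f(S_1,Y)+f(S_2,Y)$.*

(b) *If $z\notin S\cup Y$ is adjacent to $S$, then $f(S\cup\{z\},Y)\le Kf(S,Y)$.*

(c) *Let $U$ be disjoint from $S$. Let $\bar S$ consist of $S\cup U$ and all its neighbors, and assume $\bar S\cap Y=\emptyset$. Take $F=\bar S\setminus(S\cup U)$. Then $M$ depends only on $V_U$, and every function $\chi\ge0$ of $V_U$ satisfies*

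$$
\mathbb E\big[\chi\,\Phi(g(S,Y))\big]\le\mathbb E\big[\chi\min(1,4|M|^{1/4})\big]\,f(\bar S,Y). \tag{10}
$$

*Proof.* (a) By (7) and (9), $\mathbb E[g(S,Y)\mid V_O]\le g(S\cup F,Y)$. Jensen's inequality gives monotonicity in $S$, and $g$ is symmetric in its arguments. Every walk counted in $g(S_1\cup S_2,Y)$ is counted in $g(S_1,Y)$ or in $g(S_2,Y)$. This gives subadditivity.

(b) Take $F=\{z\}$, so that $M\ge\gamma$. By (6) and Markov's inequality, with conditional probability at least $1/2$,

$$
1/\hat G\le2(M+N)(1+1/\gamma).
$$

On this event,

$$
g(S,Y)\ge g_0+\frac{\min(\gamma,N)}{4(1+1/\gamma)}\ge\kappa\min(g_0+N,1),
\qquad \kappa=\frac{\min(\gamma,1)}{4(1+1/\gamma)}.
$$

The claim follows with $K=\max_I2\kappa^{-1/4}$.

(c) Here $O=U\cup O'$, where $O'$ is the complement of $\bar S\cup Y$. The set $F$ separates $S\cup U$ from $O'\cup Y$. Hence $g_0=0$ and $M$ depends only on $V_U$. Likewise $|N|=g(\bar S,Y)$ depends only on $V_{O'}$. Apply (8) conditionally on $V_O$, and use the independence of $V_U$ and $V_{O'}$. ∎

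## IV. TYPICAL AND AVERAGED DECAY

### A. The exploration algorithm

Fix distinct sites $x,y$ of a finite graph $\mathcal G$, and abbreviate $f(S)=f(S,\{y\})$. This is a positive deterministic function of the set $S$. Call $S$ *complete* if it contains a neighbor of $y$. Put

$$
\theta=2^{-16}/|\mathcal G|.
$$

We grow random sets $S_0=\{x\}\subset S_1\subset\cdots$ until a complete set is reached. One round starts from an incomplete set $S$ and from $U=\emptyset$. With $\bar S$, $F$ and $M$ as in Lemma 2(c), it proceeds as follows.

1. If $\bar S$ is complete or $f(\bar S)\ge2f(S)$, stop and declare a *success*.
2. Otherwise, if $M(z)<\theta$ for all $z\in F$, stop and declare a *failure*.
3. Otherwise, choose the first $z\in F$, in a fixed ordering, with $M(z)\ge\theta$. Add it to $U$, reveal $V_z$, update $\bar S,F,M$, and return to step 1.

After either outcome, the next round starts from the final $\bar S$. Neighbors are added only while the set is incomplete, so $y$ never belongs to $\bar S$.

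### B. The probability of success

The event that a round ends with $U=U_0$, and its outcome, depend only on $V_{U_0}$.

Every site revealed in an earlier round has all its neighbors in the current set $S$. The revealed sites are thus not adjacent to the complement of $S$. Conditionally on the history of the algorithm, the potential outside $S$ therefore has its unconditional law. So Lemma 2 applies afresh in each round.

If the round succeeds at $U=\emptyset$, it succeeds with probability one. Suppose that it does not. Each execution of step 3 starts with $f(\bar S)<2f(S)$ and adds at most $2d$ sites to $\bar S$, all adjacent to it. By Lemma 2(b), the final set satisfies

$$
f(\bar S)\le2K^{2d}f(S).
$$

In case of failure we have, moreover, $f(\bar S)<2f(S)$ and $4|M|^{1/4}\le4(\theta|\mathcal G|)^{1/4}=1/4$.

Apply (10) with $\chi$ the indicator that the round ends with $U=U_0$, and sum over $U_0$. The result is

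$$
f(S)\le2K^{2d}f(S)\,\mathbb P(\text{success})+\tfrac12f(S).
$$

Each round thus succeeds with conditional probability at least

$$
p=\tfrac14K^{-2d}, \tag{11}
$$

however small $f(S)$ is.

By Lemma 2(a), $f$ never decreases from one round to the next, and $f\le1$. A success either doubles $f$ or ends the algorithm. Hence at most

$$
n=1+\big\lfloor\log_2(1/f(\{x\}))\big\rfloor
$$

successes are needed. The number $J$ of rounds is stochastically dominated by a sum of $n$ independent geometric variables with parameter $p$. Therefore

$$
\mathbb EJ^2\le2n^2/p^2. \tag{12}
$$

### C. The typical intensity

It remains to bound the loss of intensity in one round. Let

$$
V_*=\max\big(e,\gamma,\max_zV_z\big),\qquad Q(S)=\min_{z\in S}G_S(x,z),
$$

where $G_S$ is the sum over walks that stay in $S$.

Suppose $z$ was added to $U$. Follow a walk from $x$ inside $S$ by one of the walks counted in $M(z)$ at that moment. Different pairs give different walks, because the last visit to $S$ identifies the splitting point. Hence

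$$
G_{\bar S}(x,z)\ge Q(S)\,M(z)/V_z\ge Q(S)\,\theta/V_*.
$$

Every other new site is one step from $S\cup U$, and this step contributes a factor of at least $\gamma/V_*$. Thus

$$
Q(\bar S)\ge Q(S)\,\theta\gamma/V_*^2 .
$$

Initially $Q(S_0)\ge1/V_*$, and the final set contains a neighbor of $y$. It follows that

$$
G(x,y)\ge(\theta\gamma/V_*^2)^{J+1}. \tag{13}
$$

By (6), $\mathbb EV_*\le C|\mathcal G|$. The function $\ln^2$ is concave on $[e,\infty)$, so $\mathbb E\ln^2V_*\le C\ln^2|\mathcal G|$. Equations (12) and (13) and the Cauchy–Schwarz inequality now give

$$
-\mathbb E\ln G(x,y)\le Cn\ln|\mathcal G| .
$$

Finally, $\mathbb E\ln G(x,x)\le4\ln4$ by (7). We have proved the following.

**Theorem 1.** *On every finite connected graph with degrees at most $2d$, and for $x\ne y$,*

$$
T_{\mathcal G}(x,y)\le C\,\ln|\mathcal G|\,\Big(1+\ln\frac1{f(\{x\},\{y\})}\Big). \tag{14}
$$

On two adjacent sites this gives $T(e_1)\le C$. Consequently $T(x)\le C|x|$ on $\mathbb Z^d$.

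### D. Finite-size estimates

**Decay across a box.** The first estimate is a finite-volume criterion in the spirit of Ref. [18]. Apply (10) with $S=\{0\}$, $U=\Lambda_R\setminus\{0\}$ and $Y=\Lambda_{R+1+R'}^c$. Then $|M|=g(\{0\},\Lambda_R^c)$ and $\bar S\subset\Lambda_{R+1}$. Bounding $f(\bar S,Y)$ site by site with Lemma 2(a), we obtain

$$
a(R+1+R')\le4(2R+3)^d\,a(R)\,a(R'). \tag{15}
$$

The function $a$ is decreasing. Iteration of (15) shows that the limit (4) exists and that

$$
a(R)\ge\frac{e^{-m(R+1)}}{4(2R+3)^d}. \tag{16}
$$

Taking $R=0$, where $a(0)=\Phi(2d\gamma)$, shows that $m>0$ for small $\gamma$.

**Change of coupling.** We adapt the argument of Ref. [14]. The ratio $g(\{0\},\Lambda_R^c)/\gamma$ depends only on the variables $v_z=V_z/\gamma$ at the $n\le(2R+1)^d$ sites of $\Lambda_R\setminus\{0\}$. By (5), their density has the form

$$
p_\gamma(v)=\gamma^{n/2}\rho(v)\,e^{-\gamma h(v)},
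$$

with $\rho$ and $h$ independent of $\gamma$. Let $\delta=1-\gamma/\gamma'$ and suppose $|\delta|\le1/2$. Since $p_{2\gamma'-\gamma}$ is normalized,

$$
\int \frac{p_{\gamma'}^2}{p_\gamma}\,dv=(1-\delta^2)^{-n/2}\le e^{n\delta^2}.
$$

Apply the Cauchy–Schwarz inequality to $\Phi(g/\gamma)$, which lies in $[0,1]$ and is comparable to $\Phi(g)$. This gives

$$
a_\gamma(R)\ge c\,a_{\gamma'}(R)^2\,e^{-\delta^2(2R+1)^d}. \tag{17}
$$

**From a box to a pair of sites.** Work in $\mathcal G=\Lambda_{R+1}$, where the potential on $\Lambda_R$ has the same law as on $\mathbb Z^d$. Sorting walks by their endpoints gives

$$
g(\{0\},\Lambda_R^c)\le\sum_{|y|=R+1}g(\{0\},\{y\}).
$$

Some $y$ with $|y|=R+1$ therefore has $f(\{0\},\{y\})\ge a(R)/(2R+3)^d$, and Theorem 1 bounds $T(y)$.

By symmetry we may take $y_1=R+1$. Adding $y$ to its image under reflection of the other coordinates gives $2(R+1)e_1$. With $r=R+1$, subadditivity yields

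$$
T(2re_1)\le C\ln(2r+1)\,\Big(\ln(2r+1)+\ln\frac1{a(r-1)}\Big). \tag{18}
$$

**An upper bound on the intensity.** Let $\mathcal G=\Lambda_n$ and $|x|=R+1\le n$, and root the field at $0$. Condition on the potential in $\Lambda_R\setminus\{0\}$. Splitting walks at their first exit from $\Lambda_R$ gives $\psi_x=M\cdot\hat G\delta_x$, with $|M|=g(\{0\},\Lambda_R^c)$. By (7),

$$
\mathbb E\,\Phi(\psi_x)\le4a(|x|-1). \tag{19}
$$

Since $\ln\psi\le4\ln\Phi(\psi)+\psi$ and $\mathbb E\psi_x\le1$, Jensen's inequality gives

$$
T(x)\ge-4\ln\big(4a(|x|-1)\big)-1. \tag{20}
$$

### E. Results

**Theorem 2.** *Let $\gamma,\gamma'\in I$, and define $\ell\in(0,\infty]$ by*

$$
1/\ell=m(\gamma')+|\gamma-\gamma'|^{2/d}.
$$

*Then, at coupling $\gamma$ and for all $x\in\mathbb Z^d$,*

$$
T(x)\le C\,\big(1+|x|/\ell\big)\,\ln^2\big(2+\min(|x|,\ell)\big). \tag{21}
$$

*Moreover, the following statements hold.*

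(a) *At every coupling in $I$,*

$$
4m\le\lambda\le C\,m\ln^2(2+1/m),
$$

*where the right side is zero if $m=0$.*

(b) *The set $\mathcal D=\{\gamma>0:m(\gamma)=0\}$ is closed. If $\gamma_*\in\mathcal D\cap I$, then*

$$
\lambda(\gamma)\le C\,|\gamma-\gamma_*|^{2/d}\,\ln^2\big(2+|\gamma-\gamma_*|^{-1}\big).
$$

(c) *At every $\gamma_*\in\mathcal D\cap I$, for all $x$ and all $L\ge1$,*

$$
T(x)\le C\ln^2(2+|x|),\qquad \mathbb P\big(g(\Lambda_L,\Lambda_{3L}^c)\ge c\big)\ge c .
$$

(d) *$\mathcal D$ contains every coupling at which $\liminf_nP_2(\Lambda_n)=0$, and every coupling at which the vertex-reinforced jump process is transient.*

*Proof.* If $\ell<1$ or $|\gamma-\gamma'|>\gamma'/2$, then $\ell\le C$, and (21) follows from $T(x)\le C|x|$.

Otherwise, (16) at $\gamma'$ and (17) give $a_\gamma(r-1)\ge c\,r^{-2d}$ for all integers $1\le r\le\ell$. By (18),

$$
T(2re_1)\le C\ln^2(2r+1)\qquad(1\le r\le\ell).
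$$

Any $x$ is a sum of at most $C(1+|x|/\ell)$ axis vectors, each of length one or of even length at most $2\min(|x|,\ell)$. Subadditivity proves (21). In particular,

$$
\lambda(\gamma)\le C\ell^{-1}\ln^2(2+\ell).
$$

(a) Take $\gamma'=\gamma$ for the upper bound. The lower bound follows from (20).

(b) Take $\gamma'=\gamma_*$. If $\gamma$ is a limit of points of $\mathcal D$, the resulting bound gives $\lambda(\gamma)=0$. Then $m(\gamma)=0$ by (a).

(c) The first bound is (21) with $\ell=\infty$. For the second, write

$$
g_L=g(\Lambda_L,\Lambda_{3L}^c),\qquad k_L=\mathbb E\min(1,4g_L^{1/4}).
$$

Apply (10) with $S=\Lambda_L$ and $U=\Lambda_{3L}\setminus\Lambda_L$. The set $\bar S$ lies in $\Lambda_{3L+1}$, which is tiled by $3^d$ translates of $\Lambda_L$. For $R\ge3L+1$, Lemma 2(a) gives

$$
f(\Lambda_L,\Lambda_R^c)\le3^dk_L\,f(\Lambda_L,\Lambda_{R-2L-1}^c).
$$

If $3^dk_L<1$, iteration and $a(R)\le f(\Lambda_L,\Lambda_R^c)$ would imply $m>0$. Hence $k_L\ge3^{-d}$. Since $k_L\le\mathbb P(g_L\ge u)+4u^{1/4}$, the choice $u=(3^{-d}/8)^4$ gives $\mathbb P(g_L\ge u)\ge3^{-d}/2$.

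(d) Suppose $m>0$. Hölder's inequality and $\mathbb E\psi_x\le1$ give

$$
\mathbb E\psi_x^{1/4}\le\mathbb E\Phi(\psi_x)+\mathbb P(\psi_x>1)^{3/4}\le2\big(\mathbb E\Phi(\psi_x)\big)^{3/4}.
$$

By (19) this is summable over $x$, uniformly in the box. Thus $\mathbb E\Sigma^{1/4}$ and $\mathbb E\ln\Sigma$ are uniformly bounded. By (2) and Jensen's inequality, $P_2$ stays bounded away from zero.

Next, the field at the origin with wired boundary conditions is $G_{\Lambda_R}(0,0)\,g(\{0\},\Lambda_R^c)$. The first factor is tight by (7), and the second tends to zero in probability when $m>0$. In the transient phase the product has an almost surely positive limit [9]. Transience therefore implies $m=0$. ∎

The set $\mathcal D$ is bounded away from zero by (16). For $d\ge3$ it is non-empty, because the jump process is transient at large $\gamma$ [6,7].

By (b) and (d), the critical point belongs to $\mathcal D$ under each of its usual definitions: the end of exponential localization, the point where $P_2$ vanishes, as in Ref. [3], or the threshold of transience. The theorem does not require these points to coincide.

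As $\gamma$ approaches $\gamma_c$ through the exponentially localized phase, we conclude that

$$
\frac{\ln\xi_{\rm typ}}{\ln\xi_{\rm av}}\to1,\qquad
\liminf_{\gamma\uparrow\gamma_c}\frac{\ln\xi_{\rm typ}}{|\ln(\gamma_c-\gamma)|}\ge\frac2d. \tag{22}
$$

If either length has a critical exponent $\nu$, the other has the same one. In three dimensions $\nu\ge2/3$, which is consistent with the estimate of Ref. [3].

### F. Limitations of the method

We have established continuity of the transition in terms of the localization length. Two further conclusions drawn in Ref. [3] remain unproved here.

First, we do not show that $P_q$ with $q>1$ tends to zero at $\gamma_c$. The bound $T(x)\le C\ln^2|x|$ excludes exponential and stretched-exponential decay of the typical critical intensity, but it does not exclude a summable power law. Nor does it give the logarithmic growth of $T$ expected from multifractality. The extra logarithm arises because the threshold $\theta$ is inversely proportional to the volume.

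Second, we give no upper bound on $\nu$, and we do not determine its value.

## V. DISCUSSION

On $\mathbb Z^d$ the $H^{2|2}$ model has a single localization length, up to logarithmic factors, and this length diverges at the transition. Rare configurations cannot produce a separate, much larger scale. The reason is visible in (11): as long as distant sites are reached only with small probability, a fresh exploration has a fixed chance of doubling the fractional moment $f$. An unsuccessful attempt costs only a power of the volume and does not undo earlier progress.

The geometry of the lattice enters through (15), where the number of exit points grows polynomially. On the Bethe lattice this number grows exponentially. The transition can then occur while the intensity along each fixed branch still decays exponentially. In this respect our result confirms the distinction between finite and infinite dimension proposed in Ref. [2] and tested in Ref. [3].

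It would be interesting to remove the factor $\ln|\mathcal G|$ from (14). The same proof would then give a power-law lower bound on the typical critical intensity, as required by a multifractal description.

## References

[1] M. R. Zirnbauer, Phys. Rev. B **34**, 6394 (1986); K. B. Efetov, *Supersymmetry in Disorder and Chaos* (Cambridge University Press, 1997).

[2] A. D. Mirlin and Y. V. Fyodorov, Phys. Rev. Lett. **72**, 526 (1994).

[3] T. Dupré, Phys. Rev. B **54**, 12763 (1996).

[4] M. Disertori and T. Spencer, Commun. Math. Phys. **300**, 659 (2010).

[5] A. Collevecchio and X. Zeng, Electron. J. Probab. **26** (2021); arXiv:1804.02739.

[6] M. Disertori, T. Spencer and M. R. Zirnbauer, Commun. Math. Phys. **300**, 435 (2010).

[7] C. Sabot and P. Tarrès, J. Eur. Math. Soc. **17**, 2353 (2015).

[8] C. Sabot, P. Tarrès and X. Zeng, Ann. Probab. **45**, 3967 (2017).

[9] C. Sabot and X. Zeng, J. Amer. Math. Soc. **32**, 311 (2019).

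[10] G. Letac and J. Wesołowski, J. Multivariate Anal. **175**, 104559 (2020).

[11] R. Poudevigne-Auboiron, *Monotonicity and phase transition for the VRJP and the ERRW*, J. Eur. Math. Soc. **26**, 789 (2024).

[12] R. Poudevigne and P. Wildemann, arXiv:2309.01221.

[13] I. García-Mata et al., arXiv:1904.08869 and arXiv:2209.04337.

[14] J. T. Chayes, L. Chayes, D. S. Fisher and T. Spencer, Phys. Rev. Lett. **57**, 2999 (1986).

[15] D. S. Fisher, Phys. Rev. B **51**, 6411 (1995).

[16] C. Monthus and T. Garel, arXiv:0811.1422.

[17] M. Aizenman and S. Molchanov, Commun. Math. Phys. **157**, 245 (1993).

[18] M. Aizenman, J. H. Schenker, R. M. Friedrich and D. Hundertmark, Commun. Math. Phys. **224**, 219 (2001).
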